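\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\title{The spectral gap for random convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the scattering resonances of three or more strictly convex
obstacles in $\RR^d$ which satisfy the no-eclipse condition. A
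resonance-free strip is known to exist in the plane, and in higher
dimension under a pressure condition. One expects that there is always
such a strip, and that its width at high frequency is typically
{\em half the classical escape rate}.

We prove that almost every small smooth perturbation of any such system
has an essential spectral gap at least this large, in every dimension
and for both the Dirichlet and the Neumann problem. In odd dimension
this gives exponential decay of the local energy with no pressure
condition.

We also show that the bound is optimal: the gap is almost surely
{\em equal} to half the escape rate for the Neumann problem in every
dimension, and for the Dirichlet problem in the plane.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about open chaotic systems is how quickly waves leave
a region in which some rays stay for ever. The possible decay rates are
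the imaginary parts of the scattering resonances, and one would like to
know how close to the real axis these can be at high frequency.

The standard model consists of $J\geq3$ compact convex bodies
$O_1,\dots,O_J$ in $\RR^d$, $d\geq2$. Their boundaries are smooth, with
positive principal curvatures, and they satisfy the {\em no-eclipse
condition}
\begin{equation}\label{eclipse}
O_k\cap\operatorname{conv}(O_i\cup O_j)=\emptyset
\qquad\text{whenever } k\notin\{i,j\}.
\end{equation}
Let $\Delta$ be the Dirichlet or the Neumann Laplacian outside the
obstacles. The resolvent $R(\lambda)=(-\Delta-\lambda^2)^{-1}$, as a map
$L^2_{\rm comp}\to L^2_{\rm loc}$, continues meromorphically from
$\Im\lambda>0$ across the positive real axis. Its poles are the
resonances, and the {\em essential spectral gap} is
$$
\cG=\sup\{\beta:\text{ finitely many resonances have }
\Re\lambda\geq1,\ \Im\lambda\geq-\beta\}.
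$$
Its classical counterpart is the {\em escape rate} $\gamma>0$: the
volume of the billiard trajectories which stay near the obstacles for a
time $t$ is $\e^{-\gamma t+o(t)}$. We recall the formula for $\gamma$
in Section~\ref{escape sec}.

Ikawa \cite{Ik} proved that $\cG>0$ if the trapped set is sufficiently
thin. The resulting ``pressure bound'' for $\cG$ (see also
\cite{GR,Bu,NZ}) is always smaller than $\gamma/2$ and need not be
positive. Petkov and Stoyanov \cite{PS} improved it by a small amount,
under further hypotheses if $d\geq3$. Zworski \cite{Zw} conjectured that
hyperbolic trapping always produces a gap. Bourgain and Dyatlov
\cite{BD} proved this for convex cocompact hyperbolic surfaces, and
Vacossin \cite{Vac} for obstacles in the plane. For obstacles in
dimension $d\geq3$ we know of no result without a condition on the
pressure.

As for the size of the gap, Lu, Sridhar and Zworski \cite{LSZ} observed
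numerically that the resonances of three discs concentrate near the line
$\Im\lambda=-\gamma/2$. For hyperbolic surfaces, Jakobson and Naud
\cite{JN} conjectured that
\begin{equation}\label{conj}
\cG=\gamma/2 .
\end{equation}
This threshold has been reached for the new resonances of large random
covers, in a bounded range of frequencies \cite{CMN}. At high frequency,
to our knowledge, \eqref{conj} has not been established for any
scattering system with a fractal trapped set.

In this paper we treat both questions for typical obstacles. Fix a
system as above, with boundary $\Gamma=\bigcup\Gamma_j$ and outward unit
normal $\nu$. A small function $\varphi\in C^\infty(\Gamma)$ defines a
new system, with boundary $\{x+\varphi(x)\nu(x):x\in\Gamma\}$. Choose
$\psi\in C^\infty(\RR^d;[0,1])$ equal to $1$ for $|x|\leq2$ and to $0$
for $|x|\geq3$, and for each $q\geq1$ a maximal $2^{-q}$-separated set
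$\cN_q\subset\Gamma$. We take
\begin{equation}\label{phi}
\varphi(x)=\epsilon_0\sum_{q\geq1}2^{-q^{3/2}}
\sum_{p\in\cN_q}\omega_{q,p}\,\psi\big(2^q(x-p)\big),
\end{equation}
where the $\omega_{q,p}$ are independent, with a common smooth density
supported in $[-1,1]$, and $\epsilon_0>0$ is any sufficiently small
constant. The series always converges in $C^\infty$. From now on
$\cG$, $\gamma$ and $R(\lambda)$ refer to the perturbed system.

\begin{thm}[The gap]\label{gap thm}
Let $d\geq2$, with either boundary condition. Then almost surely
$$
\cG\geq\gamma/2 .
$$
Moreover, for every $\beta<\gamma/2$ and $\zeta\in C_c^\infty(\RR^d)$
there is a $C$ such that
$\norm{\zeta R(\lambda)\zeta}\leq|\lambda|^C$ for $\Re\lambda\geq C$
and $-\beta\leq\Im\lambda\leq1$.
\end{thm}

In particular Zworski's conjecture holds for a $C^\infty$-dense set of
systems of obstacles satisfying \eqref{eclipse}, in every dimension.

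\begin{cor}\label{decay cor}
Let $d$ be odd. Almost surely, for every ball $B$ there are $c,s,C>0$
such that the solution of the exterior wave equation with Cauchy data
$u_0,u_1\in\operatorname{Dom}(1-\Delta)^s$ supported in $B$ has, at time
$t\geq0$, energy in $B$ at most
$$
C\e^{-ct}\big(\norm{(1-\Delta)^su_0}^2+\norm{(1-\Delta)^su_1}^2\big).
$$
\end{cor}

The last part of the paper deals with optimality. It is known that
{\em some} strip contains infinitely many resonances for the Neumann
problem, and for the Dirichlet problem with analytic boundary; see
\cite{CP} and the references there. We find the exact width.

\begin{thm}[Optimality]\label{sharp thm}
For the Neumann problem in any dimension $d\geq2$, and for the Dirichlet
problem in dimension $d=2$, almost surely $\cG=\gamma/2$.
\end{thm}

We do not prove optimality for the Dirichlet problem when $d\geq3$. Nor
do our results say anything about a prescribed system, such as one
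made of round balls.

The strategy has a parallel in the work of Marklof and Rudnick \cite{MR} on
quantum unique ergodicity for skew translations. For each value of
Planck's constant they change the map by an amount too small to matter
classically. They then use the invariance of an eigenfunction to pass to
a very long time. Thanks to the change, the resulting operator is
governed by a complete Gauss sum, and square-root cancellation bounds it
on {\em all} states at once. Here a resonance is a fixed vector of a
boundary operator, which we iterate $K\log|\lambda|$ times with $K$
arbitrarily large. The kernel of the iterate is an exponential sum over
rays. At each frequency we single out one layer $q$ of \eqref{phi}, too
small to affect the amplitudes of the rays but large enough to scramble
their phases. This layer has far fewer variables than there are rays.
The point is that the set of variables which a ray meets nearly
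determines the ray (Lemma~\ref{count lem}), and this is enough for
square-root cancellation.

Several ingredients are borrowed. The reduction to the boundary is
that of \cite{Ik,Ge,NSZ}, and expansions at large logarithmic times go
back to \cite{Ik,Bu,An,NZ}. That Berry's diagonal approximation
\cite{Be} predicts \eqref{conj} is well known; see \cite{FW}. Random
perturbations at small scales were used to decorrelate orbits by Gossart
\cite{Go}, Ingremeau and Vogel \cite{IV} and Moy \cite{Mo}. The use of
positivity in a mean square of the trace formula follows \cite{JN}.

\section{Scattering by several obstacles}

\subsection{Notation}
We write $A\ll B$ or $A=O(B)$ for $|A|\leq CB$, and $A\asymp B$ for
$A\ll B\ll A$. The positive constants $c,C$ may change from line to
line. Put $\sigma=-1$ for the Dirichlet problem and $\sigma=1$ for the
Neumann problem.

Let $\Phi$ be the set of all sums \eqref{phi} with
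$|\omega_{q,p}|\leq1$. It is convex, and compact in $C^\infty(\Gamma)$.
We identify the perturbed boundary with $\Gamma$ by means of
$x\mapsto x+\varphi(x)\nu(x)$, and call its normal $\nu_\varphi$. For
boundary points $x,y$ on different obstacles, let $l(x,y)$ be the length
and $e$ the unit direction of the segment from $y$ to $x$ in the
perturbed system, and put
$$
c_+(x,y)=e\cdot\nu_\varphi(y),\qquad c_-(x,y)=-e\cdot\nu_\varphi(x).
$$
For small $\epsilon_0$ the curvatures are bounded below, $l\geq l_0>0$,
and \eqref{eclipse} holds, all uniformly on $\Phi$. Hence there is a
$\kappa>0$ with the following property. If a broken line joins three
points of the obstacles, and the middle point is in a different obstacle
from the other two, then its two directions satisfy
\begin{equation}\label{turn}
|e-e'|\geq8\kappa .
\end{equation}
Decreasing $\epsilon_0$, we fix $\chi\in C^\infty(\Gamma\times\Gamma;[0,1])$,
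{\em independent of $\varphi$}, such that for all $\varphi\in\Phi$ we
have $\chi=1$ where $\min c_\pm\geq3\kappa$ and $\chi=0$ where
$\min c_\pm\leq2\kappa$.

In the rest of this section $\varphi$ is fixed, and constants may depend
on it. The parameter $\lambda$ lies in an arbitrary fixed strip
$|\Im\lambda|\leq Y$, and $\Re\lambda$ is large.

\subsection{The boundary operator}
Let $\cB_j$ be restriction to $\Gamma_j$ in the Dirichlet case, and the
normal derivative on $\Gamma_j$ in the Neumann case. Let
$H_j(\lambda)f$ be the outgoing solution of $(\Delta+\lambda^2)u=0$,
$\cB_ju=f$, outside the {\em single} obstacle $O_j$. Define
$M=M(\lambda)$ on $L^2(\Gamma)=\bigoplus L^2(\Gamma_j)$ by
$$
M_{ij}=-\cB_iH_j(\lambda)\quad(i\neq j),\qquad M_{ii}=0 .
$$
We quote the following classical facts about one convex obstacle.

\begin{prop}\label{one prop}
{\rm(a)} The obstacle $O_j$ has no resonances in the region considered.
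The operator $H_j(\lambda)$ is holomorphic and polynomially bounded in
$\lambda$, from $H^{3/2}(\Gamma_j)$ (Dirichlet) or $H^{1/2}(\Gamma_j)$
(Neumann) to $H^2_{\rm loc}$. The kernel $M(x,y)$ is smooth, and each of
its derivatives is polynomially bounded.

{\rm(b)} The semiclassical wave front set of $M(x,y)$, with
$h=1/\Re\lambda$ and including fibre infinity, lies in the graph of $dl$
over $\{c_+\geq0\}$.

{\rm(c)} On compact subsets of $\{c_+>0\}$ there is an expansion in
$C^\infty$,
$$
\e^{-\ii\lambda l(x,y)}M(x,y)\sim
\Big(\frac\lambda{2\pi\ii}\Big)^{\frac{d-1}2}
\sum_{r\geq0}g_r(x,y)\lambda^{-r}.
$$
Each $g_r$ is a smooth function of $x$, $y$ and finite jets of the
boundary at these two points. One has $g_0=-c_+l^{-(d-1)/2}$ in the
Dirichlet case and $g_0=c_-l^{-(d-1)/2}$ in the Neumann case.
\end{prop}

Indeed, $\pm M(x,y)$ is a normal derivative of the Green function of
$O_j$. Since $O_j$ is non-trapping, Vainberg's method
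\cite[Ch.~X]{Vai}, \cite[\S4.6]{DZ} gives (a), and identifies this Green
function, up to $O(|\lambda|^{-\infty})$, with the Fourier transform of
the wave kernel cut off to bounded times. Then (b) is propagation of
singularities \cite{MS}, and (c) is geometrical optics at a transversal
reflection, whose leading term is Kirchhoff's approximation \cite{MT}.
See \cite{Ge} and \cite[\S6]{NSZ} for semiclassical accounts of the
Dirichlet case.

By (a), the trace norm of $M$ is polynomially bounded.

\begin{lem}\label{res lem}
The point $\lambda$ is a resonance if and only if $1-M(\lambda)$ is not
invertible. Otherwise
$\norm{\zeta R(\lambda)\zeta}\leq|\lambda|^C(1+\norm{(1-M)^{-1}})$.
\end{lem}

\begin{proof}
Let $R_0$ be the free resolvent. Where $1-M$ is invertible,
$$
RF=R_0F+\sum_jH_jf_j,\qquad (1-M)f=-(\cB_iR_0F)_i .
$$
Since $M$ is smoothing, this gives holomorphy and the bound. Conversely
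let $f=Mf$. Then $u=\sum H_jf_j$ is outgoing and satisfies the
homogeneous boundary condition, so $\lambda$ is a resonance unless $u=0$
\cite[\S4.2]{DZ}. If $u=0$, then $H_jf_j=-\sum_{i\neq j}H_if_i$
extends to an outgoing solution on all of $\RR^d$. Such a solution
vanishes, so $f=0$.
\end{proof}

\subsection{Removing the grazing rays}
Let $T=T(\lambda)$ have the kernel $\chi(x,y)M(x,y)$. On $\supp\chi$,
\begin{equation}\label{mixed}
|\det\partial_x\partial_yl|=c_+c_-\,l^{1-d}\neq0 .
\end{equation}
By Proposition~\ref{one prop}(c) and the $L^2$ estimate for
non-degenerate oscillatory integrals, $\norm T$ is bounded in every
strip. Since $l\geq l_0$, the same estimate gives $\norm T\leq1/4$ on
the line $\Im\lambda=Y$, if $Y$ is large enough.

\begin{lem}\label{graze lem}
Suppose $\norm T\leq\tau$, where $\tau>0$ is a constant. Then for every
$N$, uniformly in $n\geq3$,
$$
\norm{M^n-MT^{n-2}M}+|\tr M^n-\tr T^n|\ll_N(2\tau)^n|\lambda|^{-N}.
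$$
\end{lem}

\begin{proof}
Put $T'=M-T$. We claim that $XT'X'$ has a kernel which is
$O(|\lambda|^{-\infty})$ in $C^\infty$ whenever $X,X'\in\{T,T'\}$. By
Proposition~\ref{one prop}(b), a point of its wave front set comes from
a broken line $y_0y_1y_2y_3$ with $c_+\geq0$ on each segment, whose
length is stationary in $y_1$ and $y_2$, and with
$(y_2,y_1)\in\supp(1-\chi)$. At $y_1$ and at $y_2$ the incoming and
outgoing directions have the same tangential part, and they differ by
\eqref{turn}. So both points are reflections, with cosines at least
$4\kappa$. Then $\chi=1$ near $(y_2,y_1)$, which proves the claim.

Now expand $(T+T')^n$. The products in which $T'$ occurs only at the
ends add up to $MT^{n-2}M$. In a product with $k\geq1$ interior factors
$T'$, at least $k/5$ of these are at mutual distance $\geq3$. Group each
of them with its two neighbours. The product then has norm at most
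$\tau^n|\lambda|^{C(k+2)}(C_{N'}|\lambda|^{-N'})^{k/5}$, for any $N'$.
There are at most $2^n$ products. For the trace we argue in the same
way with the factors arranged on a circle, using the trace norm for one
group.
\end{proof}

\section{Iterating the boundary operator}

From now on constants are uniform in $\varphi\in\Phi$, except in
estimates which involve the operators $M$ and $T$ themselves.

\subsection{Rays}
A {\em word} of length $n$ is a sequence $w=(w_0,\dots,w_n)$ in
$\{1,\dots,J\}$ with $w_k\neq w_{k-1}$. It is {\em closed} if $w_n=w_0$.
A {\em path} of type $w$ is a sequence of vertices $x_k\in\Gamma_{w_k}$
with $c_\pm(x_k,x_{k-1})>\kappa$. It is a {\em ray} if
$L=\sum l(x_k,x_{k-1})$ is stationary in $x_1,\dots,x_{n-1}$, and a
{\em closed ray} if $x_n=x_0$ and $L$ is stationary in all vertices.
With $e_k$ the direction from $x_{k-1}$ to $x_k$, stationarity is the
law of reflection
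\begin{equation}\label{reflect}
e_{k+1}-e_k=2\cos\theta_k\;\nu_\varphi(x_k),\qquad\cos\theta_k>\kappa .
\end{equation}
The next lemma is well known \cite{Ik}; we include the proof.

\begin{lem}\label{ray lem}
{\rm(a)} There is at most one ray with given type and end points. Each
closed word is the type of exactly one closed ray.

{\rm(b)} There is a $\rho<1$ such that two rays of the same type satisfy
$|x_k-x'_k|\ll\rho^{\min(k,n-k)}$.

{\rm(c)} If two consecutive vertices of one ray are within a small
distance $\eta$ of two consecutive vertices of another, then the next
$c\log(1/\eta)$ letters of the two rays agree, as far as both are
defined.
\end{lem}

\begin{proof}
Take two rays of the same type. Let $v_k=x'_k-x_k\in\RR^d$, computed in
the perturbed system, and $Q_k=(e'_k-e_k)\cdot v_k$. Convexity of the
norm gives $Q_{k+1}\geq(e'_{k+1}-e_{k+1})\cdot v_k$. Strict convexity of
the obstacles gives $\nu_\varphi(x'_k)\cdot v_k\geq c|v_k|^2$ and
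$\nu_\varphi(x_k)\cdot v_k\leq0$. So by \eqref{reflect}
$$
Q_{k+1}\geq Q_k+c|v_k|^2 .
$$
If the end points agree, then $Q_1\geq0=Q_n$, and all $v_k$ vanish. For
closed rays we sum around the cycle. This proves uniqueness.

Since $Q_k\ll|v_k|^2+|v_{k-1}|^2$, the sums
$E_r=\sum_{|j-k|\leq r}|v_j|^2$ are bounded and satisfy
$E_{r-1}\ll E_{r+1}-E_{r-1}$ for $1\leq r<\min(k,n-k)$. They therefore
grow geometrically, which gives (b).

To find a closed ray, minimize $L$ over the product of the bodies
$O_{w_k}$. By \eqref{turn} the gradient in each vertex has norm at least
$8\kappa$. So the minimizer lies on the boundary and satisfies
\eqref{reflect}, with $\cos\theta_k\geq4\kappa$.

In (c), the two reflected half-lines are $O(\eta)$-close. The first
enters its next obstacle with cosine $>\kappa$, so the second enters the
same obstacle at distance $O(\eta)$. By \eqref{eclipse} it meets no
other. Now iterate.
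\end{proof}

We write $L_w(x,y)$ for the length of the ray of type $w$ from $y$ to
$x$, and $L_w$ for that of the closed ray.

At any path, the Riemannian Hessian $W$ of $L$ in the free vertices is
the quadratic form
$$
\sum_k\frac{|\Pi_k(\xi_k-\xi_{k-1})|^2}{l(x_k,x_{k-1})}
+\sum_k\big(c_-(x_k,x_{k-1})+c_+(x_{k+1},x_k)\big)\,
\mathrm{II}(\xi_k,\xi_k).
$$
Here $\Pi_k$ projects onto $e_k^\perp$, and $\mathrm{II}>0$ is the
second fundamental form. Thus
\begin{equation}\label{hess}
c\leq W\leq C ,
\end{equation}
uniformly in $n$. As $W$ couples only neighbouring vertices, the Neumann
series shows that the blocks of $W^{-1}$ decay exponentially off the
diagonal. So $W^{-1}$ is uniformly bounded on $\ell^\infty$. By the
implicit function theorem, {\em each vertex of a ray is a smooth
function of the end points and of $\varphi$, with derivatives of every
order bounded independently of the word}. The same holds for closed
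rays. In particular, a ray whose segments lie in $\supp\chi$ persists
when the end points and $\varphi$ (in $C^2$) move by a small amount
$\eta$, and its vertices move by $O(\eta)$.

\subsection{Amplitudes and the escape rate}\label{escape sec}
The {\em amplitude} of a ray, or of a closed ray, is
$$
(\det W)^{-1/2}\prod_{k=1}^n|g_0(x_k,x_{k-1})| .
$$
We denote it by $A_w(x,y)$, or by $A_w$. By \eqref{mixed} and Hill's
formula \cite{BT},
$$
A_w^2=|\det(1-P_w)|^{-1},
$$
where $P_w$ is the linearized Poincar\'e map of the closed ray.

\begin{lem}\label{amp lem}
{\rm(a)} Let $w$ have length $n$ and occur, cyclically, in a closed word
$\hat w$ of length $n+O(1)$. Then every ray of type $w$ has
$A_w(x,y)\asymp A_{\hat w}$ and $L_w(x,y)=L_{\hat w}+O(1)$.

{\rm(b)} For closed $w$ of length $n$, the functions $L_w/n$ and
$(\log A_w)/n$ are uniformly Lipschitz on $\Phi$, for the $C^3$ norm.
\end{lem}

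\begin{proof}
On matrices satisfying \eqref{hess}, $\log\det$ is Lipschitz for the
trace norm, and changes by $O(1)$ if $O(1)$ rows and columns are
deleted. The blocks of $W$, like $l$ and $\log|g_0|$, are Lipschitz
functions of neighbouring vertices and of $\varphi$. So (a) follows from
Lemma~\ref{ray lem}(b), and (b) from the Lipschitz dependence of the
vertices on $\varphi$.
\end{proof}

We recall some thermodynamic formalism \cite{Bo}. The trapped rays are
coded by a mixing subshift of finite type. Up to $O(1)$, both $L_w$ and
$\log A_w^{-2}$ are Birkhoff sums of H\"older functions, namely the
flight length and the logarithm of the unstable Jacobian. Hence there is
a continuous, strictly increasing function $\mathcal P$ such that, for
each $\varphi$ and $s$, and $n\geq3$,
\begin{equation}\label{pressure}
\sum_{w\text{ closed of length }n}A_w^2\,\e^{sL_w}\asymp_{\varphi,s}
\e^{n\mathcal P(s)} .
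\end{equation}
The escape rate is the solution of $\mathcal P(\gamma)=0$. It is
positive because the trapped set is not an attractor
\cite[Ch.~4]{Bo}. By Lemma~\ref{amp lem}(b), $1/n$ times the logarithm
of the sum converges to $\mathcal P(s)$ uniformly on $\Phi$, and
$\gamma$ is continuous on $\Phi$.

\subsection{The kernel of $T^n$}
Call a family of functions $f_w(x,y,\varphi)$ {\em tame of size $Q_w$}
if for all $\alpha,r$ there is an integer $C$ such that
$$
\big|\partial_{x,y}^\alpha\partial_s^r f_w(x,y,\varphi+s\dot\varphi)
\big|_{s=0}\leq Cn^C\norm{\dot\varphi}_{C^C}^r\,Q_w
$$
for all words $w$ of length $n$. Call it {\em local} if it depends only
on the vertices of the ray and the germs of $\varphi$ at them. The
lengths of rays and the logarithms of their amplitudes are local and
tame of size $1$.

\begin{prop}\label{wkb prop}
There are smooth local functions $a_{w,r}(x,y,\varphi)$, tame of size
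$A_w(x,y)$, which vanish unless there is a ray of type $w$ from $y$ to
$x$ with all segments in $\supp\chi$. For closed $w$ there are local
functions $b_{w,r}(\varphi)$, tame of size $1$, with $b_{w,0}=\sigma^n$.
They have the following property. Put
$$
\cK_{n,N}(x,y,\lambda)=\sum_{w\text{ of length }n}
\e^{\ii\lambda L_w(x,y)}\sum_{r<N}a_{w,r}(x,y)\lambda^{-r}.
$$
For each $\varphi$ and each strip there is a $C_0$, independent of $N$,
such that for $n\geq3$ and large $\Re\lambda$
\begin{align}
T^n(x,y)&=\Big(\frac\lambda{2\pi\ii}\Big)^{\frac{d-1}2}
\cK_{n,N}(x,y,\lambda)+O_{N,\varphi}(C_0^n|\lambda|^{d-N}),
\label{kernel}\\
\tr T^n&=\sum_{w\text{ closed of length }n}A_w\e^{\ii\lambda L_w}
\sum_{r<N}b_{w,r}\lambda^{-r}+O_{N,\varphi}(C_0^n|\lambda|^{d-N}).
\label{trace}
\end{align}
\end{prop}

\begin{proof}
Write $T^n$ as the sum over words of the products
$T_{w_nw_{n-1}}\cdots T_{w_1w_0}$. For $n=1$ take $a_{w,r}=\chi g_r$. To
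pass from $w^-=(w_0,\dots,w_{n-1})$ to $w$ we must evaluate an integral
over $z\in\Gamma_{w_{n-1}}$ with phase
$$
l(x,z)+L_{w^-}(z,y).
$$
Since rays persist, this phase is defined on a neighbourhood of fixed
radius of the support of the integrand. Its $z$-gradient has uniformly
bounded derivatives in $x,y,z,\varphi$, because the $z$-gradient of
$L_{w^-}(z,y)$ is that of $l(z,\cdot)$ evaluated at the vertex
$x_{n-2}$. Its Hessian $W_n$ in $z$ is a Schur complement of $W$, and so
satisfies \eqref{hess} everywhere. Hence a point of the support where
the gradient is small lies close to a critical point. By
Lemma~\ref{ray lem}(a) there is at most one critical point, $z=x_{n-1}$.

Stationary phase therefore applies with constants independent of $w$;
the bounded imaginary part of $\lambda$ does not affect it. It gives the
recursion
$$
a_{w,r}(x,y)=\sum_{i=0}^r\big[D_{w,i}\,a_{w^-,r-i}\big](x_{n-1},y).
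$$
Here $D_{w,i}$ is a differential operator in $z$ of order at most $2i$,
whose coefficients are local and have uniformly bounded derivatives.
The operator $D_{w,0}$ is multiplication by
\begin{equation}\label{factor}
\chi(x,x_{n-1})\,g_0(x,x_{n-1})\,(\det W_n)^{-1/2}.
\end{equation}
Locality and the support property follow by induction.

Unwinding the recursion writes $a_{w,r}$ as a sum of $O(n^r)$ terms, in
each of which all but at most $r$ of the operators have $i=0$. A run of
such operators, from the vertex $x_k$ to the vertex $x_{k'}$, evaluates
its argument at $x_k$ and multiplies by factors \eqref{factor}. All the
vertices involved are functions of $x_{k'},y,\varphi$ with uniformly
bounded derivatives. By Leibniz' rule, a fixed derivative of $a_{w,r}$
is thus a sum of $O(n^C)$ products. In each product all but $O(1)$ of
the factors \eqref{factor} occur undifferentiated, and the remaining
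factors are bounded. The numbers $|g_0|(\det W_k)^{-1/2}$ are bounded
below and $\prod_k\det W_k=\det W$, so each product is $O(A_w(x,y))$.
This proves tameness.

Consequently the error made at the $k$-th step is
$O_N(k^{C_N}C_1^k|\lambda|^{(d-1)/2-N})$, with $C_1$ independent of $N$.
We carry it through the later steps using the boundedness of $T$ on
$L^2$, and in the last step the bound $O(|\lambda|^{(d-1)/2})$ from
$L^2$ to $L^\infty$. Summing over $k$ and $w$ gives \eqref{kernel}.

Finally put $x=y$ and integrate. The Hessian of $L_w(x,x)$ is a Schur
complement of the Hessian for closed paths. The only critical point is
the closed ray, along which $\chi=1$. One more application of stationary
phase gives \eqref{trace}.
\end{proof}

\section{Upper bounds for the resonances}

\subsection{One layer of the perturbation}\label{layer sec}
Let $\Lambda$ be a large power of $2$. Let $q$ be the largest integer
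with $2^{-q^{3/2}}\geq\Lambda^{-1/2}$, and put
$$
\delta=2^{-q^{3/2}}=\Lambda^{-1/2+o(1)},\qquad\ell=2^{-q},\qquad
\Theta=\exp\big((\log\Lambda)^{1/2}\big).
$$
Then $\log(1/\ell)\asymp(\log\Lambda)^{2/3}$, so that
\begin{equation}\label{scales}
\Theta=\ell^{-o(1)},\qquad\ell^{-1}=\Lambda^{o(1)} .
\end{equation}
All words will have length $O(\log\Lambda)$, with an arbitrary fixed
implied constant. There are $\Lambda^{O(1)}$ of them.

We freeze all layers of \eqref{phi} except the $q$-th. Write $\EE$ for
the expectation over the remaining variables $\omega_p=\omega_{q,p}$,
and $\varphi_*$ for the function obtained by setting them equal to
zero. Then $\varphi-\varphi_*=O(\delta^{1/2})$ in every $C^r$. So a ray
with segments in $\supp\chi$ for one value of $\omega$ exists for all
values, and its vertices move by $o(\ell)$. Its amplitude changes by a
factor $1+o(1)$, and its length by $o(1)$. We consider only such rays.

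Say that a vertex is {\em near} a ray if it is within $10\ell$ of one of
the vertices of that ray. Here positions are computed for $\varphi_*$
and distances are measured on $\Gamma$. Two rays are {\em related},
$w\sim w'$, if every vertex of each is near the other. These notions do
not depend on $\omega$.

Let $m=\lfloor c\log(1/\ell)\rfloor$, with $c$ small. The {\em marked}
vertices of a ray of length $n$ are $x_{jm}$ and $x_{jm+1}$, for
$0\leq jm<n$. There are $O((\log\Lambda)^{1/3})$ of them.

\begin{lem}\label{count lem}
Let $E\subset\Gamma$ have at most $(\log\Lambda)^2$ points. For large
$\Lambda$, at most $\Theta$ words are the type of a ray (for
$\varphi_*$) whose marked vertices all lie within $10\ell$ of $E$. In
particular a ray is related to rays of at most $\Theta$ types.
\end{lem}

\begin{proof}
Assign to each marked vertex a point of $E$ within $10\ell$ of it. By
Lemma~\ref{ray lem}(c), the points assigned to $x_{jm}$ and $x_{jm+1}$
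determine the letters $w_{jm},\dots,w_{(j+1)m}$. So the word is
determined by its length and the assignment. This leaves
$\exp O((\log\Lambda)^{1/3}\log\log\Lambda)$ possibilities.
\end{proof}

\begin{lem}\label{cancel lem}
Consider a bounded number of rays, either all closed or all with the
same end points. Suppose that a vertex of the first is near none of the
others. Then there is a $p\in\cN_q$ such that local functions of the
other rays do not depend on $\omega_p$, while the length $L$ of the
first satisfies
\begin{equation}\label{monotone}
-\partial L/\partial\omega_p\gg\delta\qquad\text{for all }\omega .
\end{equation}
Let $a$ be tame of size $\Lambda^{O(1)}$, and let $f=O(\Lambda^{O(1)})$
be a product of local functions of the other rays. Then for
$|\Re\lambda|\geq\Lambda^{3/4}$ and bounded $\Im\lambda$,
$$
\EE\big[\e^{\ii\lambda L}af\big]=O(\Lambda^{-\infty}).
$$
\end{lem}

\begin{proof}
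Take $p$ within $\ell$ of the vertex, and put
$\psi_p(x)=\psi((x-p)/\ell)$. For all $\omega$, the function $\psi_p$
equals $1$ at this vertex, and vanishes in a neighbourhood of every
vertex of the other rays, including any common end points. So the other
rays and their local functions do not depend on $\omega_p$. By
stationarity and \eqref{reflect},
$$
\frac{\partial L}{\partial\omega_p}=-2\epsilon_0\delta\sum_k
\cos\theta_k\,(\nu_\varphi\cdot\nu)(x_k)\,\psi_p(x_k).
$$
All terms of the sum are non-negative and one is bounded below, which
gives \eqref{monotone}. Since $\delta\psi_p=O(\delta^{1/2})$ in every
$C^r$, tameness shows that each higher derivative of $L$ in $\omega_p$
is $O(\delta(\log\Lambda)^C)$. The density of $\omega_p$ is smooth and
compactly supported. Integrating by parts $r$ times in $\omega_p$
therefore gains a factor
$(|\lambda|\delta)^{-r}\leq\Lambda^{-r/4}$, at the cost of a power of
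$\log\Lambda$.
\end{proof}

\subsection{Square-root cancellation}

\begin{prop}\label{sqrt prop}
Let $0<\beta<\beta'$. There is a $c>0$ such that for all integers
$K,N\geq1$ the following holds almost surely. If $\gamma>2\beta'$, then
for all large powers of two $\Lambda$, with
$n=\lceil K\log\Lambda\rceil$,
$$
\iint|\cK_{n,N}(x,y,\lambda)|^2\,dx\,dy\leq\Lambda^{3-cK}
$$
whenever $\Lambda\leq\Re\lambda\leq2\Lambda$ and
$-\beta\leq\Im\lambda\leq1$.
\end{prop}

\begin{proof}
Fix $\beta_1\in(\beta,\beta')$, and let $\mathcal R$ be the rectangle
$\Lambda/2\leq\Re\lambda\leq3\Lambda$, $-\beta_1\leq\Im\lambda\leq2$.
Suppose the frozen layers satisfy $\gamma(\varphi_*)\geq2\beta'$. By
compactness, $\mathcal P(2\beta_1)\leq-2c$ for all such $\varphi_*$,
with $c>0$ depending only on $\beta_1$ and $\beta'$.

Fix $x,y$ and $\lambda\in\mathcal R$. As $J\geq3$, we can close each
word $w$ by appending two letters; call the result $\hat w$. By
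Proposition~\ref{wkb prop} and Lemma~\ref{amp lem}, the term of $w$ in
$\cK_{n,N}$ is bounded, for all $\omega$, by
$$
Q_w=Cn^CA_{\hat w}(\varphi_*)\,\e^{\beta_1L_{\hat w}(\varphi_*)}.
$$
Multiply out $|\cK_{n,N}|^2$. By Lemma~\ref{cancel lem} the unrelated
pairs contribute $O(\Lambda^{-\infty})$ to the expectation. By
Lemma~\ref{count lem} and the uniform convergence noted after
\eqref{pressure}, the related pairs contribute at most
$$
\sum_{w\sim w'}Q_wQ_{w'}\leq\Theta\sum_wQ_w^2\leq\e^{-2cn+o(n)} .
$$
Thus $\EE|\cK_{n,N}|^2\ll\Lambda^{-cK}$.

By Markov's inequality, the probability that
$\gamma(\varphi_*)\geq2\beta'$ while the integral of $|\cK_{n,N}|^2$
over $\Gamma\times\Gamma\times\mathcal R$ exceeds $\Lambda^{2-cK}$ is
$O(\Lambda^{-1})$. By Borel--Cantelli this almost surely happens for
only finitely many $\Lambda$. If $\gamma(\varphi)>2\beta'$, then
$\gamma(\varphi_*)\geq2\beta'$ for large $\Lambda$. Since $\cK_{n,N}$ is
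holomorphic in $\lambda$, the mean value inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{gap thm}}
Fix a $\varphi$ for which Proposition~\ref{sqrt prop} holds for all
rational $\beta,\beta'$ and all $K,N$, and take a rational
$\beta\in(0,\gamma/2)$. Let $\Lambda\leq\Re\lambda\leq2\Lambda$,
$-\beta\leq\Im\lambda\leq1$ and $n=\lceil K\log\Lambda\rceil$. The
operator norm is at most the Hilbert--Schmidt norm, so
Lemma~\ref{graze lem} and \eqref{kernel} give
$$
\norm{M^{n+2}}\ll_{K,N}
\Lambda^{C}\big(\Lambda^{-cK/2}+\Lambda^{CK-N}\big),
$$
with $c,C$ independent of $K$ and $N$. Choosing first $K$ and then $N$
large, we get $\norm{M^{n+2}}\leq1/2$ for large $\Lambda$. Therefore
$$
(1-M)^{-1}=(1-M^{n+2})^{-1}\sum_{j=0}^{n+1}M^j
$$
exists. It is polynomially bounded, since
$\norm{M^j}\leq\Lambda^CC^j$ by Lemma~\ref{graze lem}. The theorem now
follows from Lemma~\ref{res lem}. \qed

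\subsection{Proof of Corollary \ref{decay cor}}
For odd $d\geq3$ the resolvent is meromorphic in $\mathbb C$, has no
real poles, and is symmetric under $\lambda\mapsto-\bar\lambda$. By
Theorem~\ref{gap thm} and elliptic regularity, the cut-off resolvent is
holomorphic and polynomially bounded from $L^2$ to $H^2$ in some strip
$-c\leq\Im\lambda\leq1$. Write the solution as the inverse
Fourier--Laplace transform of $R(\lambda)(u_1-\ii\lambda u_0)$ and move
the contour to $\Im\lambda=-c$, as in \cite{Ik} or \cite{DZ}. The
polynomial growth is absorbed by repeated use of
$R(\lambda)f=-\lambda^{-2}(f+R(\lambda)\Delta f)$, which does not
enlarge supports. \qed

\section{Lower bounds}

We now prove Theorem~\ref{sharp thm}. A gap larger than $\gamma/2$ would
force more than square-root cancellation in a sum over closed rays, and
we show that almost surely this does not occur. Throughout, $t$ is an
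integer and $\mu$ a real number with
\begin{equation}\label{range}
\log\Lambda\leq t\leq K\log\Lambda,\qquad
\Lambda^{3/4}\leq\mu\leq\Lambda .
\end{equation}

\subsection{A trace formula}
Let $\cW_t$ be the set of closed words whose length $n=n(w)$ satisfies
$3\leq n\leq2t/l_0$. Put
$$
B_w=\frac{A_w}{n}\,\e^{-(L_w-t)^2/2},\qquad V_t=\sum_{w\in\cW_t}B_w^2 .
$$
Expand $\sum_{r<N}b_{w,r}(\mu+z)^{-r}$ in powers of $1/\mu$ up to order
$N-1$, and integrate the result against
$(2\pi)^{-1/2}\e^{\ii z(L_w-t)-z^2/2}\,dz$. This gives
$\e^{-(L_w-t)^2/2}\sum_{r<N}\tilde b_{w,r}\mu^{-r}$, where
$\tilde b_{w,0}=\sigma^n$ and each $\tilde b_{w,r}$ is a fixed
polynomial in $L_w-t$ and the $b_{w,i}$. Define
$$
S_t(\mu)=\sum_{w\in\cW_t}B_w\,\e^{\ii\mu L_w}
\sum_{r<N}\tilde b_{w,r}\,\mu^{-r}.
$$

\begin{lem}\label{trace lem}
Fix $\varphi$ and suppose $\cG>\beta>0$. There is a $C$ with the
following property. For every $K$ there is an $N$ such that
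$|S_t(\mu)|\leq\Lambda^C\e^{-\beta t}$ in the range \eqref{range}, for
large $\Lambda$.
\end{lem}

\begin{proof}
Choose $\beta'\in(\beta,\cG)$, and $Y>0$ such that $\norm T\leq1/4$ on
$\Im\lambda=Y$. On this line Lemma~\ref{graze lem} gives
$\tr M^n\ll|\lambda|^C2^{-n}$, and so
$$
\log\det(1-M)=-\sum_{n\geq1}\frac{\tr M^n}n .
$$
By Lemma~\ref{res lem} the determinant has no zeros with
$-\beta'\leq\Im\lambda\leq2Y+\beta'$ and $\Re\lambda$ large. Its
logarithm extends to this half-strip, with real part at most the trace
norm of $M$. Apply the Borel--Carath\'eodory inequality to discs centred
on $\Im\lambda=Y$, and subtract the terms $n=1,2$. We find that
$$
G(\lambda)=\sum_{n\geq3}\frac{\tr M^n}n
$$
extends holomorphically to $-\beta\leq\Im\lambda\leq Y$, with
$|G(\lambda)|\leq|\lambda|^C$.

Consider the integral
$$
I=(2\pi)^{-1/2}\int G(\mu+z)\,\e^{-\ii zt-z^2/2}\,dz
$$
over the segment $\Im z=Y$, $|\Re z|\leq\mu^{1/2}$. Moving the segment
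to $\Im z=-\beta$ gives $I\ll\Lambda^C\e^{-\beta t}$; the vertical sides
are negligible because of the Gaussian.

On the original segment the terms with $n>C_2t$ contribute
$O(\Lambda^C2^{-C_2t}\e^{Yt})$. This is $O(\Lambda^C\e^{-\beta t})$ if
$C_2$ is large. In the other terms we insert Lemma~\ref{graze lem} and
\eqref{trace}, expand in $1/\mu$, and extend the integral to the whole
line. The total error is $O_N(\e^{Ct}\mu^{d-N})$ with $C$ independent of
$N$, and so is $O(\e^{-\beta t})$ once $N$ is large in terms of $K$.
Words with $n>2t/l_0$ have $L_w\geq2t$, and contribute
$O(\e^{Ct-t^2/2})$. What remains is $S_t(\mu)$.
\end{proof}

\subsection{The mean square}
Put
$$
Z_t=\int_{\Lambda^{3/4}}^\Lambda|S_t(\mu)|^2
\Big(1-\frac\mu\Lambda\Big)\frac{d\mu}\Lambda
=\sum_{w,w'\in\cW_t}Z_{w,w'},
$$
where $Z_{w,w'}$ is the real part of the contribution of the pair
$(w,w')$. Then
\begin{equation}\label{fejer}
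Z_{w,w'}=B_wB_{w'}\Big(\sigma^{n(w)+n(w')}F\big(\Lambda(L_w-L_{w'})\big)
+O(\Lambda^{-1/4})\Big),
\end{equation}
where $F(u)=(1-\cos u)/u^2$. Note that $0\leq F\leq F(0)=1/2$ and that
$F$ is integrable.

To show that unrelated pairs are negligible we need to count quadruples.
We freeze the layers as in Section~\ref{layer sec}. Call
$(w_1,\dots,w_4)\in\cW_t^4$ {\em covered} if every vertex of each of the
four closed rays is near one of the other three.

\begin{lem}\label{four lem}
For large $\Lambda$,
$$
\sum_{\rm covered}B_{w_1}B_{w_2}B_{w_3}B_{w_4}\leq\Theta^4V_t^2 .
$$
\end{lem}

\begin{proof}
To a covered quadruple we attach six sets $E_{ij}=E_{ji}\subset\cN_q$,
$i\neq j$. For each marked vertex of the $i$-th ray, choose a $j\neq i$
such that the vertex is near the $j$-th ray, and put into $E_{ij}$ a
point of $\cN_q$ within $\ell$ of the vertex. Each set has at most
$k_0=O((\log\Lambda)^{1/3})$ elements.

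Call a word $w$ {\em compatible} with three subsets of $\cN_q$ of size
at most $k_0$ if every point of these sets is within $11\ell$ of a
vertex of its ray, and every marked vertex is within $\ell$ of their
union. Thus $w_i$ is compatible with $(E_{ij})_{j\neq i}$. By
Lemma~\ref{count lem}, a triple is compatible with at most $\Theta$
words. A word is compatible with at most
$(C\log\Lambda)^{3k_0}\leq\Theta$ triples. Let $f(E,E',E'')$ be the sum
of $B_w$ over the compatible words. By Cauchy--Schwarz,
$\norm f_2^2\leq\Theta^2V_t$. The sum in the lemma is at most
$$
\sum f(E_{12},E_{13},E_{14})f(E_{12},E_{23},E_{24})
f(E_{13},E_{23},E_{34})f(E_{14},E_{24},E_{34}).
$$
Each of the six variables occurs in exactly two factors. Applying
Cauchy--Schwarz in one variable after another bounds this by
$\norm f_2^4$.
\end{proof}

\begin{prop}\label{mean prop}
Let $U_t$ be the sum of $B_wB_{w'}$ over the related pairs in $\cW_t$
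with $\sigma^{n(w)+n(w')}=-1$. For all $K$ and $N$, almost surely
$$
Z_t\geq\tfrac13V_t-U_t
$$
for all large powers of two $\Lambda$ and all $t$ in the range
\eqref{range}.
\end{prop}

\begin{proof}
By \eqref{fejer} and Lemma~\ref{count lem}, the related pairs contribute
at least
$$
\tfrac12V_t-U_t-O(\Theta\Lambda^{-1/4})V_t .
$$
Let $Z'_t$ be the contribution of the unrelated pairs. It suffices to
show that almost surely $|Z'_t|\leq V_t/10$ for large $\Lambda$.

As $\omega$ varies, each $B_w$ changes by a factor $1+o(1)$, so in upper
bounds we may evaluate $B_w$ and $V_t$ at $\varphi_*$. Repetitions of a
two-letter word show that $V_t\geq\e^{-Ct}\geq\Lambda^{-CK}$. Now
$$
\EE(Z'_t)^2=\sum_{w_1\not\sim w_2}\ \sum_{w_3\not\sim w_4}
\EE\big[Z_{w_1,w_2}Z_{w_3,w_4}\big].
$$
If the quadruple is not covered, we apply Lemma~\ref{cancel lem} under
the two integrals in $\mu$, and the term is $O(\Lambda^{-\infty})$. If
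it is covered, we use only that $w_1\not\sim w_2$. By \eqref{monotone},
$L_{w_1}-L_{w_2}$ is monotone in some $\omega_p$, with derivative of
size $\gg\delta$. Hence
$$
\EE F\big(\Lambda(L_{w_1}-L_{w_2})\big)\ll(\Lambda\delta)^{-1}
\leq\Lambda^{-1/2},
$$
and by \eqref{fejer} the term is $O(\Lambda^{-1/4}\prod B_{w_i})$.
Lemma~\ref{four lem} and \eqref{scales} give
$$
\EE(Z'_t)^2\ll\Lambda^{-1/5}V_t^2 .
$$
Now apply Chebyshev's inequality, sum over $t$ and $\Lambda$, and use
Borel--Cantelli.
\end{proof}

\subsection{Close vertices in the plane}
For the Neumann problem $U_t=0$. For the Dirichlet problem we must show
that related rays usually have the same number of reflections. Call a
closed word {\em crowded} if two vertices of its ray, with different
indices modulo $n$, are within $30\ell$ of each other. Put
$p_w=A_w^2\e^{\gamma L_w}$. By \eqref{pressure}, the closed words of
each length have total weight $\sum p_w\asymp1$.

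\begin{lem}\label{crowd lem}
Let $d=2$ and fix $\varphi$. There are $c,C>0$ such that, for small
$\ell$ and $n\geq C\log(1/\ell)$, the crowded words of length $n$ have
total weight $O(n^2\ell^c)$.
\end{lem}

\begin{proof}
The weights are invariant under cyclic shifts and reversal. At the cost
of a factor $O(n^2)$ we may therefore assume that the close vertices are
$x_0$ and $x_r$, with $2\leq r\leq n/2$ fixed, and that
$\cos\theta_0\geq\cos\theta_r$. Let $b=\lfloor c_1\log(1/\ell)\rfloor$
with $c_1$ small, and fix all letters outside the window
$r+b<k\leq r+2b$. We claim that at most one filling of the window has
these properties.

Suppose there are two, with vertices $x_k$ and $x'_k$. Let $s_k$ be the
arc length from $x_k$ to $x'_k$, and $y_k=\pm s_k\cos\theta_k$. By
Lemma~\ref{ray lem}(b), $y_k=O(\rho^b)$ for $-n/4\leq k\leq r$, and
$y_k=O(\rho^{n/5})$ at the left end of this range. With the usual choice
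of signs, the linearized law of reflection reads
$$
\frac{y_{k+1}-y_k}{l_{k+1}}-\frac{y_k-y_{k-1}}{l_k}
=\frac{2\varkappa_k}{\cos\theta_k}\,y_k
+O(y_{k-1}^2+y_k^2+y_{k+1}^2),
$$
where $l_k=l(x_k,x_{k-1})$ and $\varkappa_k$ is the curvature at $x_k$.
So $|y_k|\geq|y_{k-1}|$ implies $|y_{k+1}|\geq(1+c)|y_k|$. Thus $|y_k|$
decreases on an initial stretch, where it is $O(\rho^{n/5})$, and from
the following index on it grows by a factor at least $1+c$ at each step.

The two words differ in the window, so Lemma~\ref{ray lem}(c) gives
$\max(|y_{r-1}|,|y_r|)\geq\e^{-Cb}$. This is much larger than
$\rho^{n/5}$. It follows that $|y_r|\geq\e^{-Cb}$, and that
$|y_r|\geq(1+c)|y_0|$ whether or not $0$ belongs to the initial stretch.
Since $\cos\theta_0\geq\cos\theta_r$, we get $s_r-s_0\gg\e^{-Cb}$. But
$|x_r-x_0|$ and $|x'_r-x'_0|$ are both $O(\ell)$, so $s_r-s_0=O(\ell)$.
For small $c_1$ this is a contradiction, and the claim is proved.

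Since $J\geq3$, any two consecutive letters can be refilled in at least
one other way, all other letters being kept. By Lemma~\ref{amp lem}(a)
this changes $p_w$ by a bounded factor. So for the probability measure
proportional to $p_w$, a given filling of two consecutive letters has
conditional probability at most $1-c$, given all the other letters. A
given filling of the window then has conditional probability at most
$(1-c)^{\lfloor b/2\rfloor}$, which is bounded by a positive power of
$\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{sharp thm}}
Fix a $\varphi$ for which Proposition~\ref{mean prop} holds for all
integers $K,N$, and let $0<\beta<\cG$. In view of
Theorem~\ref{gap thm} it suffices to prove $2\beta\leq\gamma$.

The closed words of length $n$ have total weight $\sum p_w\asymp1$, and
$l_0n\leq L_w\ll n$. So there is an integer $t\asymp n$ for which those
with $|L_w-t|\leq1$ have weight $\gg1/n$. Hence there are arbitrarily
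large $t$ with
\begin{equation}\label{V large}
V_t\gg t^{-3}\e^{-\gamma t}.
\end{equation}
Fix $K\geq2$, and take $N$ from Lemma~\ref{trace lem}. For each such $t$
let $\Lambda$ be the least power of two with $t\leq K\log\Lambda$.

We claim that $U_t=o(V_t)$. Only the planar Dirichlet case needs a
proof. If $w\sim w'$ and $w$ is not crowded, then different vertices of
$w$ cannot be within $10\ell$ of the same vertex of $w'$, so
$n(w)\leq n(w')$. Every pair counted in $U_t$ therefore contains a
crowded word. By Lemma~\ref{count lem} and Cauchy--Schwarz,
$$
U_t\leq2\Theta(V_tV'_t)^{1/2},\qquad
V'_t=\sum_{w\in\cW_t\text{ crowded}}B_w^2 .
$$
Words of length less than $C\log(1/\ell)=o(t)$ contribute
$O(\e^{-t^2/5})$ to $V'_t$. For the others we use
$B_w^2\ll\e^{-\gamma t}p_w$ and Lemma~\ref{crowd lem}. This gives
$V'_t\ll t^3\ell^c\e^{-\gamma t}$. By \eqref{V large} and
\eqref{scales}, $U_t\ll\Theta t^3\ell^{c/2}V_t=o(V_t)$, as claimed.

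Proposition~\ref{mean prop} and Lemma~\ref{trace lem} now give
$$
t^{-3}\e^{-\gamma t}\ll Z_t\leq\Lambda^{2C}\e^{-2\beta t}
\ll\e^{(2C/K-2\beta)t}
$$
for arbitrarily large $t$. Thus $2\beta\leq\gamma+2C/K$. Since $C$ does
not depend on $K$, we conclude that $2\beta\leq\gamma$. \qed

\begin{thebibliography}{99}

\bibitem{An}
N.\,Anantharaman, Entropy and the localization of eigenfunctions,
{\em Ann. of Math.} {\bf 168} (2008) 435--475.

\bibitem{Be}
M.V.\,Berry, Semiclassical theory of spectral rigidity,
{\em Proc. Roy. Soc. London} A {\bf 400} (1985) 229--251.

\bibitem{BT}
S.V.\,Bolotin and D.V.\,Treschev, Hill's formula,
{\em Russian Math. Surveys} {\bf 65} (2010) 191--257.

\bibitem{BD}
J.\,Bourgain and S.\,Dyatlov, Spectral gaps without the pressure
condition, {\em Ann. of Math.} {\bf 187} (2018) 825--867.

\bibitem{Bo}
R.\,Bowen, {\em Equilibrium states and the ergodic theory of Anosov
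diffeomorphisms}, Lecture Notes in Math. {\bf 470} (Springer, 1975).

\bibitem{Bu}
N.\,Burq, Contr\^ole de l'\'equation des plaques en pr\'esence
d'obstacles strictement convexes, {\em M\'em. Soc. Math. France}
{\bf 55} (1993).

\bibitem{CMN}
I.\,Calder\'on, M.\,Magee and F.\,Naud, Spectral gap for random Schottky
surfaces, arXiv:2407.21506.

\bibitem{CP}
Y.\,Chaubet and V.\,Petkov, Dynamical zeta functions for billiards,
arXiv:2201.00683.

\bibitem{DZ}
S.\,Dyatlov and M.\,Zworski, {\em Mathematical theory of scattering
resonances} (Amer. Math. Soc., 2019).

\bibitem{FW}
F.\,Faure and T.\,Weich, Global normal form and asymptotic spectral gap
for open partially expanding maps, {\em Comm. Math. Phys.} {\bf 356}
(2017) 755--822.

\bibitem{GR}
P.\,Gaspard and S.A.\,Rice, Semiclassical quantization of the scattering
from a classically chaotic repellor, {\em J. Chem. Phys.} {\bf 90}
(1989) 2242--2254.

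\bibitem{Ge}
C.\,G\'erard, Asymptotique des p\^oles de la matrice de scattering pour
deux obstacles strictement convexes, {\em M\'em. Soc. Math. France}
{\bf 31} (1988).

\bibitem{Go}
L.\,Gossart, Flat traces for a random partially expanding map,
{\em Ann. Henri Poincar\'e} {\bf 21} (2020).

\bibitem{Ik}
M.\,Ikawa, Decay of solutions of the wave equation in the exterior of
several convex bodies, {\em Ann. Inst. Fourier} {\bf 38} (1988)
113--146.

\bibitem{IV}
M.\,Ingremeau and M.\,Vogel, Improved $L^\infty$ bounds for
eigenfunctions under random perturbations in negative curvature,
arXiv:2403.13739.

\bibitem{JN}
D.\,Jakobson and F.\,Naud, On the critical line of convex co-compact
hyperbolic surfaces, {\em Geom. Funct. Anal.} {\bf 22} (2012) 352--368.

\bibitem{LSZ}
W.T.\,Lu, S.\,Sridhar and M.\,Zworski, Fractal Weyl laws for chaotic
open systems, {\em Phys. Rev. Lett.} {\bf 91} (2003) 154101.

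\bibitem{MR}
J.\,Marklof and Z.\,Rudnick, Quantum unique ergodicity for parabolic
maps, {\em Geom. Funct. Anal.} {\bf 10} (2000) 1554--1578.

\bibitem{MS}
R.B.\,Melrose and J.\,Sj\"ostrand, Singularities of boundary value
problems I, {\em Comm. Pure Appl. Math.} {\bf 31} (1978) 593--617.

\bibitem{MT}
R.B.\,Melrose and M.E.\,Taylor, Near peak scattering and the corrected
Kirchhoff approximation for a convex obstacle, {\em Adv. Math.}
{\bf 55} (1985) 242--315.

\bibitem{Mo}
J.\,Moy, Smooth spectral statistics of random perturbations of
Schr\"odinger operators near Anosov energy levels, arXiv:2610.09869.

\bibitem{NSZ}
S.\,Nonnenmacher, J.\,Sj\"ostrand and M.\,Zworski, Fractal Weyl law for
open quantum chaotic maps, {\em Ann. of Math.} {\bf 179} (2014)
179--251.

\bibitem{NZ}
S.\,Nonnenmacher and M.\,Zworski, Quantum decay rates in chaotic
scattering, {\em Acta Math.} {\bf 203} (2009) 149--233.

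\bibitem{PS}
V.\,Petkov and L.\,Stoyanov, Analytic continuation of the resolvent of
the Laplacian and the dynamical zeta function, {\em Anal. PDE} {\bf 3}
(2010) 427--489.

\bibitem{Vac}
L.\,Vacossin, Spectral gap for obstacle scattering in dimension 2,
{\em Anal. PDE} {\bf 17} (2024) 1019--1126.

\bibitem{Vai}
B.R.\,Vainberg, {\em Asymptotic methods in equations of mathematical
physics} (Gordon and Breach, 1989).

\bibitem{Zw}
M.\,Zworski, Mathematical study of scattering resonances,
{\em Bull. Math. Sci.} {\bf 7} (2017) 1--85.

\end{thebibliography}
\end{document}
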